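\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Hypotheses}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks
\numberwithin{equation}{section}

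\title[Kernel estimates for the linear Boltzmann equation]{Kernel estimates, Harnack inequality and diffusion limits for the linear Boltzmann equation with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two-sided Gaussian bounds and a parabolic Harnack inequality, uniform in the Knudsen number, for the linear Boltzmann equation with bounded velocities and a measurable, time-dependent scattering kernel which may vanish on large sets. The geometric control condition is necessary and sufficient for these estimates. We then solve, in every dimension, the problem of simultaneous diffusion approximation and homogenization for non-periodic media.
\end{abstract}

\maketitle

\section{Introduction}
This paper is devoted to pointwise estimates for the linear Boltzmann equation
\begin{equation}\label{eq}
\partial_tf+v\cdot\nabla_xf=\cL f:=\int_Vk(t,x,v,w)\big(f(t,x,w)-f(t,x,v)\big)\mu(dw),\qquad x\in\R^d,\ v\in V,
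\end{equation}
the basic model of neutron transport and radiative transfer. Here $\mu$ is a centred probability measure with compact support $V\subset\R^d$, for instance the uniform measure on the unit sphere, and the scattering kernel $k\ge0$ is bounded and measurable.

For uniformly parabolic equations in divergence form with measurable coefficients, H\"older continuity, the Harnack inequality and two-sided Gaussian bounds go back to Nash, Moser and Aronson \cite{Nash,Moser,Aronson}. Much of this theory has been carried over to kinetic equations whose collision operator is a local or nonlocal diffusion in $v$ (see, e.g., \cite{GIMV,IS,AN}). These results rest on the hypoelliptic gain of integrability.

Equation \eqref{eq} has no such gain: singularities of the datum travel along straight lines forever. The theory for variable coefficients has mostly dealt with confined geometries. On the torus, Bernard and Salvarani \cite{BS} and Han-Kwan and L\'eautaud \cite{HKL} characterized exponential relaxation by the \emph{geometric control condition}, which asks that every sufficiently long free trajectory meet a fixed amount of scatterers. Dietert, H\'erau, Hutridurga and Mouhot \cite{DHHM} obtained quantitative $L^2$ rates when the scattering rate is bounded from below on a suitable control domain. Evans and Moyano \cite{EM} proved a pointwise lower bound of Doeblin type for continuous rates and open sets of velocities. They point out that their argument stops at the unit sphere, where more collisions are needed and the rate becomes entangled with the transport. In the whole space, $L^2$ decay at the rate of the heat equation is known for $x$-independent kernels \cite{BDMMS}. We are not aware of a counterpart of the theorems of Nash, Moser and Aronson for \eqref{eq}, even when $k=\sigma(x)$ lies between two positive constants.

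A related question is whether \eqref{eq} always has a diffusion limit as the mean free path $\eps$ tends to zero, when the medium varies with $\eps$ in an arbitrary way. Fixed media, possibly with optically thin inclusions, and periodic media are well understood (see \cite{BBGS,GP,BBP} and the references therein). The non-periodic problem was posed by Bardos and Hutridurga \cite{BH}. They solved it for $d=1$, for differentiable rates which oscillate on a scale not smaller than $\eps^2$. For $d\ge2$ they had to assume that the rate converges to a fixed one in $H^{-1/2}$ faster than $\eps$.

Here we answer both questions, assuming on $k$ only the control condition and the usual balance condition. For $\tau=t-s$ large, the fundamental solution of \eqref{eq} is the sum of a measure of mass at most $e^{-c\tau}$ and of a function $\Gamma$ which satisfies
\[
c\tau^{-d/2}e^{-C|x-y|^2/\tau}\le\Gamma(t,x,v;s,y,w)\le C\tau^{-d/2}e^{-c|x-y|^2/\tau}.
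\]
The lower bound holds for $(x-y)/\tau$ in any compact subset of the interior of the convex hull of $V$ (Theorem \ref{thm:gauss}). Nonnegative solutions satisfy a Harnack inequality (Theorem \ref{thm:harnack}), and bounded solutions are H\"older continuous down to the scale of the mean free path (Corollary \ref{cor:holder}). For kernels comparable to an isotropic one, each of these properties is equivalent to the control condition (Theorem \ref{thm:equiv}). Finally, every family of media has, along a subsequence, a uniformly parabolic diffusion limit, and the solutions converge locally uniformly (Theorem \ref{thm:limit}). This settles the problem of \cite{BH} for bounded velocities (Corollary \ref{cor:BH}) and gives an almost sure local limit theorem in stationary ergodic media (Theorem \ref{thm:random}). We do not treat unbounded velocities.

The proofs have two main ingredients. The first one is a local Doeblin bound, which covers the sphere and measurable time-dependent rates. To obtain it we observe that, between two long free flights, the rate can be replaced by its local mean. This is a form of velocity averaging \cite{GLPS}, used in the spirit of Bourgain's argument for distances in sets of positive density \cite{Bourgain}. The second one is a cancellation estimate which makes up for the lack of reversibility. It plays the role that cycle decompositions have in the upper bounds of \cite{Mathieu,DK} for centred Markov chains (for symmetric chains, see \cite{MSC}). With these at hand we adapt classical arguments, which are credited where they are used.

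The plan is the following. Section \ref{sec:prel} contains the assumptions and some facts on free flights, and Section \ref{sec:lower} the Doeblin bound. The Gaussian estimates are proved in Section \ref{sec:kernel}. In Section \ref{sec:harnack} we derive the Harnack inequality and prove the necessity of the control condition. Section \ref{sec:limit} deals with diffusion limits. Section \ref{sec:examples} collects some examples, including one which shows that the results fail for discrete velocities.

\smallskip

\paragraph{\bf Notation.}
$B(x,r)$ is the open ball of $\R^d$ and $B_r=B(0,r)$. We endow $X=\R^d\times V$ with the measure $m=dx\otimes\mu$, denote its points by $z=(x,v)$ and $z'=(y,w)$, and write $\|\cdot\|_p$ and $(\cdot,\cdot)$ for the $L^p$ norm and the $L^2$ product. We set $\av{f}=\int_Vf\,d\mu$ and $\bar f=\vartheta*_x\av f$, where $\vartheta\in C_c^\infty(B_{1/4})$ is a fixed even probability density. Further,
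\[
\phi_y=|B_1|^{-1}\one_{B(y,1)\times V},\qquad Sf(x)=(f,\phi_x).
\]
Suprema, infima and oscillations of solutions are essential ones, and are taken also over $v\in V$. The positive constants $c,C$ may change at each occurrence. Unless otherwise stated, they depend only on the data $\mu,\Lambda,T,\gamma$ introduced below.

\section{Standing assumptions and preliminary results}\label{sec:prel}
Except where we say otherwise, the following conditions are in force.

\begin{hyp}\label{hyp}
\begin{enumerate}[\rm (i)]
\item $\mu$ is a probability measure on $\R^d$, $d\ge1$, with support $V\subset\overline{B_1}$. It satisfies $\av v=0$ and gives no mass to affine hyperplanes.
\item $k:\R\times\R^d\times V\times V\to[0,\Lambda]$ is a Borel function and
\[
\Sigma(t,x,v):=\int_Vk(t,x,v,w)\mu(dw)=\int_Vk(t,x,w,v)\mu(dw).
\]
\item $k(t,x,v,w)\ge\sigma(t,x)$ for a Borel function $\sigma\ge0$, and there exist $T,\gamma>0$ such that
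\begin{equation}\label{gcc}
\frac1T\int_0^T\sigma(t+r,x+rv)\,dr\ge\gamma\qquad\text{for a.e. }(t,x,v)\in\R\times X.
\end{equation}
\end{enumerate}
\end{hyp}

By (i), the interior $\cV$ of $\conv V$ contains the origin. Since the left-hand side of \eqref{gcc} is continuous along each line, \eqref{gcc} holds for every $t$ and a.e. $(x,v)$.

\subsection{The evolution operator}
A solution of \eqref{eq} in an open set $O\subset\R^{1+d}$ is a function $f\in L^1_{\rm loc}(O\times V)$ which satisfies the equation in the sense of distributions for $\mu$-a.e. $v$. We recall some standard facts (see \cite[Chapter XXI]{DL}). Solutions are absolutely continuous along almost every characteristic and are continuous in time with values in $L^1_{\rm loc}$. Iterating Duhamel's formula along characteristics, with loss rate $\Sigma$, one obtains the evolution operator $U(t,s)$, $s\le t$. The value $U(t,s)f(x,v)$ is the integral of $f$ against a probability measure supported in $\overline{B(x,t-s)}\times V$. Thus $U(t,s)$ acts on $L^1_{\rm loc}(X)$, and a local solution satisfies $f(t)=U(t,s)f(s)$ at the points whose backward cone, down to time $s$, lies in $O$.

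By Hypothesis \ref{hyp}(ii), $\av{\cL f}=0$. Hence
\begin{equation}\label{mass}
\partial_t\av f+\dv\av{vf}=0,
\end{equation}
and $U(t,s)$ preserves the integral and is a contraction in every $L^p(X)$. Up to the change $v\mapsto-v$, the adjoint $U(t,s)^*$ is the evolution operator from $-t$ to $-s$ associated with the kernel $k(-t,x,-w,-v)$, which again satisfies Hypotheses \ref{hyp}. Therefore all our estimates hold also for adjoints. Finally, solutions in $L^2_{\rm loc}$ satisfy
\begin{equation}\label{square}
(\partial_t+v\cdot\nabla_x-\cL)f^2=-q(f),\qquad q(f):=\int_Vk(t,x,v,w)\big(f(w)-f(v)\big)^2\mu(dw),
\end{equation}
and, for every function $f$,
\begin{equation}\label{qbounds}
|\cL f|^2\le\Lambda q(f),\qquad\av{q(f)}\le4\Lambda\av{f^2}.
\end{equation}

The \emph{kernel} of a positive operator $P$ is the measure $\pi$ on $X\times X$ such that $(Pf,g)=\int g(z)f(z')\,d\pi$. We say that it is at least (at most) $b$ on a set if $\pi\ge b\,m\otimes m$ (respectively, $\pi\le b\,m\otimes m$) there. This is a local property.

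\subsection{Free flights}
Let $a$ be the law in $\R^{1+d}$ of $(r,rv)$, where $r$ is uniform in $[0,1]$ and $v$ is independent of $r$ with law $\mu$. We set $\cA g=a*g$ and $\cC=\{(t,tu):t\ge0,\ u\in\conv V\}$, and denote by $\mathsf t_\eta$ the translation by $\eta\in\R^{1+d}$.

\begin{lemma}\label{lem:flight}
\begin{enumerate}[\rm (i)]
\item The convolution power $a^{*(d+1)}$ has a density $h$.
\item $\omega(\delta):=\sup_{|\eta|\le\delta}\|(\mathsf t_\eta-I)\cA\|_{L^2\to L^2}$ tends to $0$ as $\delta\to0$.
\item There exists $\zeta_0\in\R^{1+d}$ with the following property: for every compact set $F\subset\zeta_0+\cC$ there are $N\in\N$ and $c_0>0$ such that $a^{*(N+1)}$ has a density which is at least $c_0$ on $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Independent velocities $v_0,\dots,v_d$ are almost surely affinely independent. In that case $(r_i)\mapsto\sum_ir_i(1,v_i)$ is an isomorphism of $\R^{1+d}$.

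(ii) Since $\hat a^{\,d+1}=\hat h$, the Fourier transform $\hat a$ vanishes at infinity. The claim follows from Plancherel's theorem.

(iii) The function $\psi=(h\wedge1)*(h\wedge1)\le h*h$ is continuous and is positive at some point $\zeta_0$. Hence $\psi*a^{*n}$ is continuous and is positive on $\zeta_0+\supp a^{*n}$. By Carath\'eodory's theorem, each $(t,x)\in\cC$ equals $\sum_{i=0}^dt_i(1,v_i)$ with $t_i\ge0$ and $v_i\in V$, so it belongs to $\supp a^{*n}$ for every $n\ge t+d+1$. Thus $\psi*a^{*n}$ has a positive minimum on $F$ when $n$ is large.
\end{proof}

\section{A local lower bound for the evolution operator}\label{sec:lower}
This section contains the only direct use of the control condition.

\begin{proposition}\label{prop:doeblin}
Let $K\subset\cV$ be compact and $r_0\ge1$. There exist $T_0\ge1$ and $c>0$, depending also on $K$ and $r_0$, such that, whenever $T_0\le t-s\le2T_0$ and $u\in K$, the kernel of $U(t,s)$ is at least $c$ on the set $\{|x-y-(t-s)u|<r_0\}$.
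\end{proposition}

\begin{proof}
We divide the proof into four steps.

{\em Step 1}. We fix the parameters. Since $\{1\}\times K$ is a compact subset of the interior of the cone $\cC$, there is $t_0\ge2$ such that
\[
F=\{\tau(1,u)+\eta:\ t_0\le\tau\le2t_0,\ u\in K,\ |\eta|\le4d+10\}\subset\zeta_0+\cC.
\]
Let $N$ and $c_0$ be given by Lemma \ref{lem:flight}(iii), and choose $M$ such that $\Lambda^{d+1}\int_{\{h>M\}}h\le\gamma^{d+1}/2$.

Let $L\ge r_0$ be a large integer multiple of $T$, to be fixed in Step 3. If $f$ solves \eqref{eq}, then $f(Lt,Lx,v)$ solves the equation with kernel $Lk(Lt,Lx,v,w)$, which lies between $\sigma(Lt,Lx)$ and $L\Lambda$. In the rest of the proof $U$ is the evolution operator of this equation, and $\sigma$ stands for $\sigma(L\,\cdot)$, regarded also as a multiplication operator. Then $\sigma\le\Lambda$, and \eqref{gcc} holds with $T/L$ in place of $T$, hence also with $1$ in place of $T$. In particular,
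\begin{equation}\label{Asigma}
\cA\sigma\ge\gamma,\qquad\cA^*\sigma\ge\gamma,\qquad\tilde\sigma:=\int\sigma(\cdot+TL^{-1}\eta)\,a(d\eta)\ge\gamma\qquad\text{a.e.}
\end{equation}
It is enough to prove that
\begin{equation}\label{goal}
(U(t,s)f,g)\ge c\|f\|_1\|g\|_1
\end{equation}
when $t_0\le t-s\le2t_0$, $u\in K$, $|x-y-(t-s)u|<1$, and $f,g\ge0$ are bounded and supported in $B(y,1)\times V$ and $B(x,1)\times V$, respectively. The assertion then follows with $T_0=Lt_0$.

{\em Step 2}. We replace $\sigma$ by its mean $\tilde\sigma$. The operator $\sigma-\tilde\sigma$ is an average of operators $\sigma-\mathsf t_\eta\sigma\mathsf t_{-\eta}=(I-\mathsf t_\eta)\sigma+\mathsf t_\eta\sigma(I-\mathsf t_{-\eta})$ with $|\eta|\le2T/L$. Since $\cA$ is a contraction which commutes with translations, $\|\cA(\sigma-\tilde\sigma)\cA\|_{L^2\to L^2}\le2\Lambda\omega(2T/L)$. In $\cA(\sigma\cA)^N$ every factor $\sigma$ stands between two factors $\cA$. Replacing them one at a time, and then using $\tilde\sigma\ge\gamma$, we obtain
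\begin{equation}\label{replace}
(\cA(\sigma\cA)^Np,p')\ge\gamma^N(\cA^{N+1}p,p')-2N\Lambda^N\omega(2T/L)\|p\|_2\|p'\|_2
\end{equation}
for all nonnegative $p,p'\in L^2(\R^{1+d})$.

{\em Step 3}. We turn \eqref{replace} into a pointwise bound. By Lemma \ref{lem:flight}(i), the measures $(\sigma\cA)^{d+1}\delta_\zeta$ and $(\sigma\cA^*)^{d+1}\delta_{\zeta'}$ have densities $p_\zeta\le\Lambda^{d+1}h(\cdot-\zeta)$ and $p'_{\zeta'}\le\Lambda^{d+1}h(\zeta'-\cdot)$. By \eqref{Asigma}, the operators $\sigma\cA$ and $\sigma\cA^*$ multiply the integral of a nonnegative function by at least $\gamma$. So both densities have integral at least $\gamma^{d+1}$ for a.e. $\zeta,\zeta'$. The operator
\[
\mathcal B=\cA(\sigma\cA)^{N+2d+2}=(\cA\sigma)^{d+1}\,\cA(\sigma\cA)^N\,(\sigma\cA)^{d+1}
\]
has the integral kernel $b(\zeta',\zeta)=(\cA(\sigma\cA)^Np_\zeta,p'_{\zeta'})$. This quantity does not increase if we set $p_\zeta=0$ where $h(\cdot-\zeta)>M$, and similarly for $p'_{\zeta'}$. The truncated functions have integral at least $\gamma^{d+1}/2$ and $L^2$ norm at most $\Lambda^{d+1}\sqrt M$, and they are supported within distance $2d+2$ of $\zeta$ and $\zeta'$. If
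\begin{equation}\label{near}
|\zeta'-\zeta-(t-s)(1,u)|\le6,
\end{equation}
then the difference of their supports lies in $F$, and \eqref{replace} gives
\[
b(\zeta',\zeta)\ge\tfrac14c_0\gamma^{N+2d+2}-2NM\Lambda^{N+2d+2}\omega(2T/L).
\]
As $N,M,c_0$ do not depend on $L$, Lemma \ref{lem:flight}(ii) allows us to fix $L$ so that the right-hand side is a positive number $c_1$.

{\em Step 4}. Let $f,g$ be as in \eqref{goal}, and define on $\R^{1+d}$
\begin{align*}
\Phi(r,\xi)&=\one_{[s,s+1]}(r)\int_Vf(\xi-(r-s)w,w)\,\mu(dw),\\
\Phi'(r,\xi)&=\one_{[t-1,t]}(r)\int_Vg(\xi+(t-r)v,v)\,\mu(dv).
\end{align*}
Set $\varrho(r,\cdot)=e^{L\Lambda(r-s)}\av{U(r,s)f}$ for $r\ge s$ and $\varrho=0$ for $r<s$. The loss rate is at most $L\Lambda$ and the scattering kernel is at least $\sigma$. Hence Duhamel's formula gives
\[
\varrho\ge\Phi+\cA\sigma\varrho,\qquad e^{L\Lambda(t-s)}(U(t,s)f,g)\ge(\sigma\varrho,\Phi').
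\]
Iterating the first inequality we get $\varrho\ge\mathcal B\sigma\Phi$. All $\zeta\in\supp\Phi$ and $\zeta'\in\supp\Phi'$ satisfy \eqref{near}. Therefore, by Step 3 and the control condition,
\[
e^{2L\Lambda t_0}(U(t,s)f,g)\ge c_1\int\sigma\Phi\int\sigma\Phi'\ge c_1\gamma^2\|f\|_1\|g\|_1.\qedhere
\]
\end{proof}

From now on $T_0$ is the time which corresponds to $K=\{0\}$ and $r_0=1$. We call \emph{step} any operator $P=U(t,s)$ with $T_0\le t-s\le2T_0$. Every $U(t,s)$ with $t-s\ge T_0$ is a product of steps. By Proposition \ref{prop:doeblin} there is a constant $\theta\in(0,1)$ such that every step splits, as in \cite{Nummelin}, into
\begin{equation}\label{split}
P=\theta S+H,\qquad0\le H\le P,\qquad H1=H^*1=1-\theta.
\end{equation}
For a convex function $\Phi$, Jensen's inequality gives $\Phi(Pf)\le\theta\Phi(Sf)+H\Phi(f)$, that is,
\begin{equation}\label{jensen}
P\Phi(f)-\Phi(Pf)\ge\theta\big(S\Phi(f)-\Phi(Sf)\big).
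\end{equation}
As a first consequence, the dissipation controls local oscillations, also where there are no scatterers.

\begin{lemma}\label{lem:coerc}
Let $f,F\in L^2$ satisfy $\partial_tf+v\cdot\nabla_xf=\cL f+F$ in a neighbourhood of the closure of $Z=(s,s+T_0)\times B(x_0,T_0+1)$. Then
\[
\int_{B(x_0,1/4)}\big(\av{|f-\bar f|^2}+|\nabla\bar f|^2\big)(s,x)\,dx\le C\int_Z\av{q(f)+F^2}\,dt\,dx.
\]
\end{lemma}

\begin{proof}
The left-hand side is at most a constant times the variance of $f(s)$ on $B(x_0,1/2)\times V$. Let first $F=0$ and $P=U(s+T_0,s)$. By \eqref{jensen} and \eqref{square},
\[
\theta\big(Sf(s)^2-(Sf(s))^2\big)\le Pf(s)^2-(Pf(s))^2=\int_s^{s+T_0}U(s+T_0,r)q(f)(r)\,dr.
\]
At $x\in B(x_0,1/2)$, the first member is at least $2^{-d}\theta$ times that variance. We integrate over $B(x_0,1/2)\times V$. By conservation of mass, the last member is then bounded by the integral of $q(f)$ over the backward cone of this ball, which lies in $Z$.

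For general $F$ we apply this to $f_1(r)=U(r,s)f(s)$. By Duhamel's formula, the $L^2$ norm of $f-f_1$ on the cone is bounded by a constant times that of $F$. We conclude using $q(f_1)\le2q(f)+2q(f-f_1)$ and \eqref{qbounds}.
\end{proof}

\section{Kernel estimates}\label{sec:kernel}

\subsection{Weighted inequalities for one step}
Let $W=e^\psi$, where $\psi:\R^d\to\R$ has Lipschitz constant at most $\alpha\le2$. For $p=1,2$ we set
\begin{align*}
\cE_p(g)&=\iint_{|x-y|<1}W(x)|g(z)-g(z')|^p\,m(dz)m(dz'),\\
O_pg(\xi)&=\iint\phi_\xi(z)\phi_\xi(z')|g(z)-g(z')|^p\,m(dz)m(dz').
\end{align*}
Two points at distance less than $1$ belong to $B(\xi,1)$ for all $\xi$ in a ball of radius $1/2$. Hence
\begin{equation}\label{OE}
\int_{\R^d}W\,O_pg\,d\xi\ge c\,\cE_p(g).
\end{equation}
The next lemma is the cancellation estimate mentioned in the introduction.

\begin{lemma}\label{lem:cancel}
Let $P$ be a step and $g\in L^\infty(X)$. If $g$ has compact support, or if $W$ is integrable, then
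\begin{gather}
\Big|\int W(Pg-g)\,dm\Big|\le C\alpha\,\cE_1(g),\label{cancel}\\
\int W(Pg)^2dm+c\,\cE_2(g)\le(1+C\alpha^2)\int Wg^2dm.\label{energy}
\end{gather}
\end{lemma}

\begin{proof}
Let $\cE_1^r$ be defined as $\cE_1$, with the integral extended to $|x-y|<r$. If $|x-y|<3r/2$, then every point of $B((x+y)/2,r/4)$ is at distance less than $r$ from $x$ and from $y$. Averaging the triangle inequality over these points and over $V$, we get $\cE_1^{3r/2}\le C_r\cE_1^r$. Hence $\cE_1^{2T_0+1}\le C\cE_1$.

Write $P=U(t,s)$. Since $\av v=0$ and $Sg$ does not depend on $v$, \eqref{mass} gives
\[
\int W(Pg-g)\,dm=\int_s^t\!\!\int\nabla W\cdot v\,\big(U(r,s)g-Sg\big)\,dm\,dr.
\]
Set $D(z')=\int_{B(y,2T_0+1)\times V}|g(z')-g|\,dm$. If $|x-y|\le2T_0$, then $|g(z')-Sg(x)|\le CD(z')$. As $U(r,s)g(x,v)$ is an average of such values $g(z')$, it follows that $|U(r,s)g-Sg|\le CU(r,s)D$. Moreover, $|\nabla W|\le\alpha W$ and $U(r,s)^*W\le CW$. So the last integral is at most $C\alpha\int WD\,dm=C\alpha\cE_1^{2T_0+1}(g)$ in absolute value. This proves \eqref{cancel}.

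Since $Sg^2-(Sg)^2=\frac12O_2g$, from \eqref{jensen}, \eqref{OE} and \eqref{cancel} we obtain
\[
\int W(Pg)^2dm+c\,\cE_2(g)\le\int WP(g^2)\,dm\le\int Wg^2dm+C\alpha\,\cE_1(g^2).
\]
By the Cauchy--Schwarz inequality, $\cE_1(g^2)^2\le C\cE_2(g)\int Wg^2dm$, and \eqref{energy} follows from Young's inequality.
\end{proof}

\subsection{The averaged kernel}
Let $P_1,P_2,\dots$ be consecutive steps. We set
\[
f_n=P_n\cdots P_1\phi_y,\qquad p_n(x,y)=(f_n,\phi_x),\qquad n\ge0,
\]
so that $p_n$ is the kernel of $SP_n\cdots P_1S$. The upper bound for $p_n$ combines Nash's inequality \cite{Nash} with exponential weights \cite{Davies}, whose slope decreases along dyadic times (compare \cite{Grig}).

\begin{lemma}\label{lem:upper}
For $n\ge0$ and $0\le\alpha\le1$,
\begin{gather}
\|e^{\alpha|\cdot-y|}f_n\|_2\le C(n+1)^{-d/4}e^{C\alpha^2n},\label{weighted}\\
p_n(x,y)\le C(n+1)^{-d/2}e^{-c|x-y|^2/(n+1)}.\label{pupper}
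\end{gather}
\end{lemma}

\begin{proof}
{\em Step 1}. Let $\alpha=0$ and $W=1$. Then $\cE_2(g)=2|B_1|(g-Sg,g)$. The operator $S$ annihilates $g-\av g$, and acts on $\av g$ as a Fourier multiplier not larger than $1-c\min\{1,|\xi|^2\}$. Since $\|f_n\|_1=1$, splitting the frequencies at $|\xi|=r\le1$ gives
\[
Y_n:=\|f_n\|_2^2\le Cr^d+Cr^{-2}\cE_2(f_n).
\]
As $Y_n\le Y_0$, we may take $r=cY_n^{1/d}$ and obtain $\cE_2(f_n)\ge cY_n^{1+2/d}$. By \eqref{energy}, $Y_{n+1}\le Y_n-cY_n^{1+2/d}$, whence $Y_n\le C(n+1)^{-d/2}$.

{\em Step 2}. Put $N_i=2^{id/2}\|e^{2^{-i}|\cdot-y|}f_{4^i}\|_2$. We apply \eqref{energy} $3\cdot4^i$ times with $W=e^{2^{-i}|\cdot-y|}$, and then use the Cauchy--Schwarz inequality and Step 1:
\[
N_{i+1}\le C2^{id/2}\|e^{2^{-i-1}|\cdot-y|}f_{4^i}\|_2\le C\big(2^{id/2}\|f_{4^i}\|_2\big)^{1/2}N_i^{1/2}\le CN_i^{1/2}.
\]
Since $N_0\le C$, the sequence $(N_i)$ is bounded by a constant.

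In proving \eqref{weighted} we may assume $n\ge1$ and $\alpha\ge n^{-1/2}$. Choose $i$ with $2^{-i-1}<\alpha\le2^{-i}$, so that $4^i\le n$. Applying \eqref{energy} from $4^i$ to $n$ with $W=e^{2\alpha|\cdot-y|}$, we bound the left-hand side of \eqref{weighted} by $C\alpha^{d/2}e^{C\alpha^2n}$. As $\alpha^{d/2}=n^{-d/4}(\alpha^2n)^{d/4}$, \eqref{weighted} follows.

{\em Step 3}. With $l=\lfloor n/2\rfloor$ we have
\begin{equation}\label{halves}
p_n(x,y)=(P_l\cdots P_1\phi_y,\ P_{l+1}^*\cdots P_n^*\phi_x).
\end{equation}
Estimate \eqref{weighted} and its version for adjoints yield $p_n(x,y)\le C(n+1)^{-d/2}e^{C\alpha^2n-\alpha|x-y|}$. Since $p_n(x,y)=0$ for $|x-y|>2T_0n+2$, we can take $\alpha=c|x-y|/(n+1)$ with $c$ small.
\end{proof}

For the lower bound we use Nash's logarithmic functional (see \cite{Nash,FS}). One step controls large increments of the logarithm only linearly, so we work with a Poincar\'e inequality in $L^1$.

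\begin{lemma}\label{lem:lower}
There exists a constant $n_0$ such that $p_n(x,y)\ge cn^{-d/2}$ whenever $n\ge n_0$ and $|x-y|\le\sqrt n$.
\end{lemma}

\begin{proof}
Let $\alpha=n^{-1/2}$ and consider the probability density $W(\xi)=\prod_{j=1}^d\frac\alpha2e^{-\alpha|\xi_j-y_j|}$. Fix $\delta\in(0,1)$ and $y'$ with $|y'-y|\le\sqrt n$, and set
\[
u_i=n^{d/2}P_i\cdots P_1\phi_{y'},\qquad g_i=\log(u_i+\delta),\qquad G_i=\int Wg_i\,dm,\qquad E_i=\cE_1(g_i).
\]
We claim that there is a constant $M$, independent of $\delta$, such that
\begin{equation}\label{Gbound}
G_l\ge-M,\qquad n/3\le l\le n,
\end{equation}
provided that $n$ is large and $\alpha|\log\delta|\le1$.

{\em Step 1}. If $Y$ is a bounded centred random variable and $b=\frac12\EE|Y|=\EE Y^+$, then
\[
\EE e^Y=\EE(e^Y-Y)\ge\EE(e^{Y^+}-Y^+)\ge e^b-b\ge\cosh b.
\]
Hence \eqref{jensen}, with $\Phi=-\log$, gives
\[
g_{i+1}-P_{i+1}g_i\ge\theta\big(\log Se^{g_i}-Sg_i\big)\ge\theta\log\cosh\big(\tfrac14O_1g_i\big).
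\]
We integrate against $W$ and use the convexity of $\log\cosh$, \eqref{OE} and \eqref{cancel}. This yields $G_{i+1}-G_i\ge2c_1\min\{E_i,E_i^2\}-C\alpha E_i$ for a constant $c_1>0$. Thus, for $n$ large,
\begin{equation}\label{Gstep}
G_{i+1}-G_i\ge c_1\min\{E_i,E_i^2\}-C/n.
\end{equation}

{\em Step 2}. The elementary inequality $\int_\R|\varphi-\varphi(0)|e^{-\alpha|r|}dr\le\alpha^{-1}\int_\R|\varphi'|e^{-\alpha|r|}dr$, used in each variable, gives an $L^1$ Poincar\'e inequality for the weight $W$, with constant $C/\alpha$. We apply it to $\bar g_i$. Since $\int W(|g_i-\bar g_i|+|\nabla\bar g_i|)\,dm\le CE_i$, we obtain
\begin{equation}\label{poinc}
\int W|g_i-G_i|\,dm\le C\alpha^{-1}E_i.
\end{equation}

Let $n/6\le i\le n$. By \eqref{weighted}, there is a constant $\lambda$ such that the probability density $n^{-d/2}u_i$ has mass at least $3/4$ in $B(y',\lambda\sqrt n)\times V$. For a small constant $b\in(0,1)$, the subset $Z$ where $u_i\ge b$ still carries mass $1/2$. The $L^2$ bound in \eqref{weighted} then gives $m(Z)\ge cn^{d/2}$, so that $\int_ZW\,dm\ge c$. If $G_i\le2\log b$, then $g_i-G_i\ge|G_i|/2$ on $Z$, and \eqref{poinc} gives $E_i\ge c\alpha|G_i|$. In this case also $\alpha|G_i|\le\alpha|\log\delta|\le1$. By \eqref{Gstep}, there are therefore positive constants $M_0$ and $c_2$, independent of $\delta$, such that
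\begin{equation}\label{riccati}
G_{i+1}-G_i\ge c_2G_i^2/n\qquad\text{if }G_i\le-M_0\text{ and }n/6\le i\le n.
\end{equation}

If $G_i>-M_0$ for some $i\in[n/6,l]$, then $G_l\ge-M_0-C$ by \eqref{Gstep}. Otherwise, \eqref{riccati} gives $|G_{i+1}|^{-1}\ge|G_i|^{-1}+c_2/n$ for $n/6\le i<l$, and $|G_l|\le7/c_2$ for $n$ large. This proves \eqref{Gbound}.

{\em Step 3}. Let $u$ and $u^*$ be the two functions in \eqref{halves}, multiplied by $n^{d/2}$. We apply \eqref{Gbound} to both, with $y'=y$ and $y'=x$ respectively. By Jensen's inequality, and since $W\le n^{-d/2}$,
\[
e^{-2M}\le\int W(u+\delta)(u^*+\delta)\,dm\le n^{d/2}p_n(x,y)+3\delta.
\]
It remains to choose $\delta=e^{-2M}/6$ and then $n_0$.
\end{proof}

\subsection{Two-sided Gaussian bounds}
We come to the first main result.

\begin{theorem}\label{thm:gauss}
Assume Hypotheses $\ref{hyp}$ and write $\tau=t-s$.
\begin{enumerate}[\rm (i)]
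\item For $\tau\ge T_0$ there is an operator $0\le\cR(t,s)\le U(t,s)$, with norm at most $e^{-c\tau}$ in every $L^p(X)$, $1\le p\le\infty$, such that for all $f\ge0$
\begin{equation}\label{GU}
U(t,s)f(x,v)\le\frac C{\tau^{d/2}}\int_{\R^d}e^{-c|x-y|^2/\tau}\av f(y)\,dy+\cR(t,s)f(x,v)\qquad\text{a.e.}
\end{equation}
\item For every compact set $K\subset\cV$ there are $T_1,c,C$, depending also on $K$, such that for $\tau\ge T_1$ and $f\ge0$
\begin{equation}\label{GL}
U(t,s)f(x,v)\ge\frac c{\tau^{d/2}}\int_{x-\tau K}e^{-C|x-y|^2/\tau}\av f(y)\,dy\qquad\text{a.e.}
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Write $U(t,s)=P_n\cdots P_1$, split $P_i=\theta S+H_i$ as in \eqref{split}, and set $\cR(t,s)=H_n\cdots H_1$. Its norm is at most $(1-\theta)^n$. Sorting the other terms by the first and the last occurrence of $S$, we have
\[
U(t,s)-\cR(t,s)=\sum_{i\le j}H_n\cdots H_{j+1}Z_{ij}H_{i-1}\cdots H_1,
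\]
where $Z_{ii}=\theta S$ and $Z_{ij}=\theta^2SP_{j-1}\cdots P_{i+1}S$ for $i<j$. Let $l=n-j+i-1$ be the number of outer factors. By \eqref{pupper}, the kernel of $Z_{ij}$ at $(x',y')$ is at most $C(n-l)^{-d/2}e^{-c|x'-y'|^2/n}$. The outer factors have total mass $(1-\theta)^l$ and displace the endpoints by at most $2T_0l$ in all, so that $|x'-y'|^2\ge\frac12|x-y|^2-4T_0^2ln$. We decrease $c$ until $b:=(1-\theta)e^{4cT_0^2}<1$. Each value of $l$ corresponds to $l+1$ pairs $(i,j)$, and $n\le(l+1)(n-l)$. Hence the kernel of $U(t,s)-\cR(t,s)$ is at most
\[
Cn^{-d/2}e^{-c|x-y|^2/(2n)}\sum_{l\ge0}(l+1)^{1+d/2}b^l.
\]

(ii) We have $P_n\cdots P_1\ge\theta^2SP_{n-1}\cdots P_2S$. By Lemma \ref{lem:lower}, there are constants $\tau_0$ and $\kappa$ such that the kernel of $U(t,s)$ is at least $c\tau^{-d/2}$ on $\{|x-y|<\kappa\sqrt\tau\}$ if $\tau\ge\tau_0$. We now chain this estimate. Given $x,y$, let
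\[
l=1+\big\lfloor9\kappa^{-2}|x-y|^2/\tau\big\rfloor,\qquad r=\tfrac\kappa3\sqrt{\tau/l}\ge|x-y|/l.
\]
If $\tau\ge2\tau_0$ and $|x-y|\le\kappa'\tau$ for a small constant $\kappa'$, then $\tau/l\ge\tau_0$. We divide $[s,t]$ into $l$ equal parts and take $l+1$ balls of radius $r$, with centres equally spaced from $y$ to $x$. Points of consecutive balls are at distance less than $3r$. So in each time interval a fixed fraction of the mass passes from one ball to the next, and the kernel of $U(t,s)$ is at least $c^lr^{-d}\ge c\tau^{-d/2}e^{-C|x-y|^2/\tau}$ on $B(x,r)\times B(y,r)$.

If $|x-y|>\kappa'\tau$ and $u=(x-y)/\tau\in K$, we chain instead Proposition \ref{prop:doeblin}, with $r_0=2$, along unit balls centred on the same segment. For $\tau$ large, the kernel is at least $e^{-C\tau}$ near $(x,y)$. This suffices, because $\tau\le C|x-y|^2/\tau$.
\end{proof}

\begin{remark}
The particles which have not collided form a singular part of the kernel of mass at least $e^{-\Lambda\tau}$, so the size of $\cR(t,s)$ is optimal. Since the kernel vanishes for $x-y\notin\tau\conv V$, the open set $\cV$ in (ii) cannot be enlarged. The function $\Gamma$ of the introduction is the maximum of the kernel of $U(t,s)-\cR(t,s)$ and of the kernel in \eqref{GL}.
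\end{remark}

From \eqref{GU} and the finite speed of propagation we also get, for all $\tau=t-s\ge0$,
\begin{equation}\label{bump}
U(t,s)\phi_y(x,v)+U(t,s)^*\phi_y(x,v)\le C(1+\tau)^{-d/2}e^{-c|x-y|^2/(1+\tau)}.
\end{equation}

\section{Harnack inequality and necessity of the control condition}\label{sec:harnack}
We pass from kernel bounds to local estimates through killed kernels and balayage, as in \cite{FS,BaH}. For $R>0$ let $\chi=\one_{B_{2R}}$, and for a step $P$ let $P^\chi=\chi P\chi$.

\begin{lemma}\label{lem:killed}
Let $R$ be large and let $P_1,\dots,P_N$ be consecutive steps, of total duration between $R^2$ and $4R^2$. Then the kernel of $P_N^\chi\cdots P_1^\chi$ is at least $cR^{-d}$ for $x,y\in B_{3R/2}$.
\end{lemma}

\begin{proof}
Let $x,y\in B_{7R/4}$. The functions $\ell_i=(1-\chi)P_iP^\chi_{i-1}\cdots P_1^\chi\phi_y$ vanish on $B_{2R}$, and their masses add up to at most $1$. By \eqref{bump},
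\[
p_n(x,y)-(P_n^\chi\cdots P_1^\chi\phi_y,\phi_x)=\sum_{i=1}^n(\ell_i,P_{i+1}^*\cdots P_n^*\phi_x)\le CR^{-d}.
\]
Let $\eta>0$ be a small constant, and consider a block of consecutive killed steps, whose number is between $\eta R^2/3$ and $\eta R^2$. We bound its first and last factors from below by $\theta\chi S\chi$. By the last display and Lemma \ref{lem:lower}, for $R$ large the kernel of the block is at least $c(\eta R^2)^{-d/2}$ when $x,y\in B_{7R/4}$ and $|x-y|<\sqrt\eta R/2$. The $N$ steps can be grouped into such blocks, whose number is comparable with $1/\eta$. For $\eta$ small, these are enough to chain along any segment in $B_{3R/2}$ with balls of radius $\sqrt\eta R/6$, as in the proof of Theorem \ref{thm:gauss}(ii).
\end{proof}

\begin{theorem}\label{thm:harnack}
Assume Hypotheses $\ref{hyp}$. There exist $R_0,c,C$ with the following property. Let $R\ge R_0$, let $f\ge0$ be a solution in $Q=(0,5R^2)\times B_{3R}$, and set $Q^-=(2R^2,3R^2)\times B_R$, $Q^+=(4R^2,5R^2)\times B_R$. Then
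\begin{equation}\label{H1}
\frac1{m(Z)}\int_Zf(t)\,dm\le C\inf_{Q^+}f
\end{equation}
for every $t\in(2R^2,3R^2)$ and every Borel set $Z\subset B_R\times V$ with $m(Z)\ge e^{-cR}$. Moreover,
\begin{equation}\label{H2}
\sup_{Q^-}f\le C\inf_{Q^+}f+Ce^{-cR}\sup_Qf.
\end{equation}
\end{theorem}

\begin{proof}
Fix $t\in(2R^2,3R^2)$ and $t'\in(4R^2,5R^2)$. Choose times $R^2=t_0<\dots<t_n=t<\dots<t_N=t'$ such that each $P_i=U(t_i,t_{i-1})$ is a step, with $t_0,\dots,t_n$ independent of $t'$. The functions $f_i=\chi f(t_i)$ satisfy $f_i\ge P_i^\chi f_{i-1}$, with equality on $B_{3R/2}$. Let $\chi'=\one_{B_{3R/2}}$ and define $w_0=\nu_0=\chi'f_0$ and
\[
w_i=\chi'f_i+(1-\chi')P_i^\chi w_{i-1},\qquad\nu_i=w_i-P_i^\chi w_{i-1}=\chi'P_i^\chi(f_{i-1}-w_{i-1}).
\]
By induction, $0\le w_i\le f_i$, with $w_i=f_i$ on $B_{3R/2}$. Therefore $0\le\nu_i\le\chi'f_i$, and $\nu_i$ vanishes on $B_{5R/4}$ for $i\ge1$ and $R$ large. Moreover,
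\begin{equation}\label{balayage}
w_j=\sum_{i\le j}P_j^\chi\cdots P_{i+1}^\chi\nu_i.
\end{equation}
Set $I=\sum_{i\le n}\|\nu_i\|_1$. Taking $j=N$ and using Lemma \ref{lem:killed}, we get $f(t')\ge cR^{-d}I$ on $B_R$. Hence $I\le CR^d\inf_{Q^+}f$.

Now take $j=n$ in \eqref{balayage}. On $B_R$ the terms with $t-t_i<R/4$ vanish. To the others we apply \eqref{GU}. The Gaussian kernel is at most $CR^{-d}$ there, since either $|x-y|\ge R/4$, or $i=0$ and $t-t_0\ge R^2$. Thus, on $B_R$,
\[
f(t)\le CR^{-d}I+\sum_{t-t_i\ge R/4}\cR(t,t_i)\nu_i.
\]
The last sum has $L^1$ norm at most $e^{-cR}I$ and $L^\infty$ norm at most $Ce^{-cR}\sup_Qf$. Both assertions follow, after decreasing $c$.
\end{proof}

The last term in \eqref{H2} is needed, because a thin beam which enters from the lateral boundary is only exponentially attenuated. We now write $Q_r=(t_0-r^2,t_0)\times B(x_0,r)$, for an arbitrary point $(t_0,x_0)$.

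\begin{corollary}\label{cor:holder}
There exists a constant $\beta>0$ such that every bounded solution in $Q_R$ satisfies
\begin{equation}\label{holder}
\osc_{Q_r}f\le C\Big(\frac{1+r}R\Big)^\beta\osc_{Q_R}f,\qquad0<r\le R.
\end{equation}
Bounded solutions in $(-\infty,t_0)\times\R^d$ are constant, and so are nonnegative time-independent solutions in the whole space.
\end{corollary}

\begin{proof}
We apply \eqref{H1}, suitably translated and with $Z=B_R\times V$, to $\sup_{Q_{3R}}f-f$ and to $f-\inf_{Q_{3R}}f$, and add the results. This gives $\osc_{Q_R}f\le(1-c)\osc_{Q_{3R}}f$ for $R$ large. Iteration yields \eqref{holder}, and letting $R\to\infty$ we get the first Liouville property. For the second one, apply \eqref{H1} to $f-\inf f$ with $Z$ fixed, and let $R\to\infty$.
\end{proof}

The control condition cannot be weakened in any of these results.

\begin{theorem}\label{thm:equiv}
Assume Hypotheses $\ref{hyp}${\rm(i)--(ii)}, and suppose that $\sigma\le k\le\Lambda'\sigma$ for a Borel function $\sigma=\sigma(t,x)\ge0$ and a constant $\Lambda'$. The following properties, each with some choice of constants and uniformly under space-time translations, are equivalent:
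\begin{enumerate}[\rm (a)]
\item the control condition \eqref{gcc};
\item the upper bound in Theorem $\ref{thm:gauss}${\rm(i)};
\item the lower bound \eqref{GL}, for a closed ball $K$ centred at the origin;
\item the Harnack inequality \eqref{H1};
\item the oscillation estimate \eqref{holder}.
\end{enumerate}
\end{theorem}

\begin{proof}
We have shown that (a) implies the other properties, and that (d) implies (e). Suppose that (a) fails. As in \cite{BS,HKL}, we consider a thin beam. For all $\tau,\delta>0$ there are $s\in\R$ and a set $Z\subset X$ of positive measure on which $\int_0^\tau\Sigma(s+r,y+rw,w)\,dr\le\delta$. We may shrink $Z$ so that $m(Z)\le\delta$ and the sets $Z_r=\{(y+rw,w):(y,w)\in Z\}$, $0\le r\le\tau$, have diameter less than $1$. The solution $f(t)=U(t,s)\one_Z$ takes values in $[0,1]$, has mass $m(Z)$, and satisfies $f(s+r)\ge e^{-\delta}$ on $Z_r$.

Property (b) would give $e^{-\delta}\le C\delta\tau^{-d/2}+e^{-c\tau}$, which is false for $\tau$ large and $\delta$ small. Next, the mass of $f(s+\tau)$ outside $Z_\tau$ is at most $\delta m(Z)$. For a fixed large $\tau$, (c) would bound it from below by $c_\tau(|\tau K|-\delta)m(Z)$, which is false for $\delta$ small. Finally, take $R=\sqrt\tau$, $t_0=s+\tau$ and $x_0$ in the projection of $Z_\tau$. Then $\osc_{Q_2}f\ge e^{-\delta}-\delta/|B_2|$, which contradicts (e) for $\tau$ large and $\delta$ small.
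\end{proof}

\section{Diffusion limits}\label{sec:limit}
Let $(k_\eps)_{\eps>0}$ be any family of kernels which satisfy Hypotheses \ref{hyp} with the same $\mu,\Lambda,T,\gamma$. We denote by $\cL_\eps$ and $q_\eps$ the collision operator and the dissipation associated with $k_\eps(t/\eps^2,x/\eps,v,w)$, and consider
\begin{equation}\label{eqeps}
\eps^2\partial_tf_\eps+\eps v\cdot\nabla_xf_\eps=\cL_\eps f_\eps.
\end{equation}
By scaling, \eqref{holder} becomes
\begin{equation}\label{holdereps}
\osc_{Q_r}f_\eps\le C\Big(\frac{\eps+r}R\Big)^\beta\osc_{Q_R}f_\eps.
\end{equation}
By the Arzel\`a--Ascoli argument, every locally bounded sequence of solutions, with $\eps\to0$, has therefore a subsequence which converges in $L^\infty_{\rm loc}$ to a continuous function of $(t,x)$. We identify the limits by the scheme of $H$-convergence \cite{MT}; compensated compactness was used for kinetic equations in \cite{GP}. Set
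\[
j_\eps=\eps^{-1}\av{vf_\eps},\qquad e_\eps=\eps^{-2}\av{q_\eps(f_\eps)},\qquad d_\eps=\eps^{-2}\av{|f_\eps-\bar f_\eps|^2}+|\nabla\bar f_\eps|^2,
\]
where $\bar f_\eps$ is now defined with the mollifier $\eps^{-d}\vartheta(\cdot/\eps)$. Then $|j_\eps|^2\le d_\eps$, and by \eqref{mass} and \eqref{square}
\begin{equation}\label{laws}
\partial_t\av{f_\eps}+\dv j_\eps=0,\qquad\partial_t\av{f_\eps^2}+\eps^{-1}\dv\av{vf_\eps^2}=-e_\eps.
\end{equation}
Integrating Lemma \ref{lem:coerc} with respect to $(s,x_0)$ and rescaling, we get for open sets $F$
\begin{equation}\label{de}
\int_Fd_\eps\le C\int_{F_\eps}e_\eps,\qquad F_\eps=F+[0,\eps^2T_0]\times B_{\eps(T_0+2)},
\end{equation}
provided that the equation holds in $F_\eps$.

\subsection{Arbitrary media}
\begin{lemma}\label{lem:monotone}
Let $f_\eps$ be solutions of \eqref{eqeps} in an open set $O$ which converge in $L^2_{\rm loc}(O\times V)$ to a function $\rho(t,x)$. Then $\nabla\rho\in L^2_{\rm loc}$, $(j_\eps)$ is bounded in $L^2_{\rm loc}$, and each of its weak limit points $j$ satisfies
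\begin{equation}\label{mono}
\partial_t\rho+\dv j=0,\qquad-j\cdot\nabla\rho\ge c\big(|\nabla\rho|^2+|j|^2\big)\quad\text{a.e. in }O.
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\in C_c^\infty(O)$ and let $O'\Subset O$ be a neighbourhood of its support. Applying \eqref{de} to the level sets of $\eta^2$, we obtain for small $\eps$
\begin{equation}\label{deeta}
\int\eta^2d_\eps\le C\int\eta^2e_\eps+C_\eta\eps^2\int_{O'}e_\eps.
\end{equation}
By \eqref{qbounds} the last term is bounded. Since $\av v=0$,
\begin{equation}\label{flux}
\eps^{-1}\av{vf_\eps^2}=\big\langle v\,\eps^{-1}(f_\eps-\bar f_\eps)(f_\eps+\bar f_\eps)\big\rangle.
\end{equation}
Testing the second equation in \eqref{laws} with $\eta^2$ thus gives $\int\eta^2e_\eps\le C_\eta+C_\eta(\int\eta^2d_\eps)^{1/2}$. Together with \eqref{deeta}, this shows that $e_\eps$ and $d_\eps$ are bounded in $L^1_{\rm loc}$. In particular, the last term in \eqref{deeta} tends to $0$, $\nabla\bar f_\eps\rightharpoonup\nabla\rho$ in $L^2_{\rm loc}$, and $j_\eps$ is bounded in $L^2_{\rm loc}$.

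Let $j_\eps\rightharpoonup j$. The first assertion in \eqref{mono} follows from \eqref{laws}. Since $f_\eps+\bar f_\eps\to2\rho$ strongly, \eqref{flux} converges to $2\rho j$ in the sense of distributions. In the same sense,
\[
e_\eps\to-\partial_t\rho^2-2\dv(\rho j)=-2j\cdot\nabla\rho.
\]
The chain rule applies because, locally, $\rho\in L^2_tH^1_x$ and $\partial_t\rho\in L^2_tH^{-1}_x$. Weak lower semicontinuity in \eqref{deeta} now gives $\int\eta^2(|\nabla\rho|^2+|j|^2)\le-C\int\eta^2j\cdot\nabla\rho$ for every $\eta$.
\end{proof}

For a bounded measurable uniformly elliptic matrix $A(t,x)$, we denote by $\Gamma_A(t,x;s,y)$ the fundamental solution of
\begin{equation}\label{parab}
\partial_t\rho=\dv(A\nabla\rho).
\end{equation}
It is jointly continuous for $t>s$, has Gaussian bounds, and represents all bounded weak solutions of the Cauchy problem \cite{Aronson}.

\begin{theorem}\label{thm:limit}
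Every sequence $\eps\to0$ has a subsequence for which there exists a measurable matrix $A(t,x)$, with $A\xi\cdot\xi\ge c(|\xi|^2+|A\xi|^2)$ for all $\xi\in\R^d$, having the following properties.
\begin{enumerate}[\rm (i)]
\item If, along a further subsequence, solutions $f_\eps$ in an open set converge in $L^2_{\rm loc}$ to $\rho(t,x)$, then $j_\eps\rightharpoonup-A\nabla\rho$ and $\rho$ solves \eqref{parab}. This property determines $A$.
\item If $f_\eps(s)=f_0\in L^2(X)\cap L^\infty(X)$, then $f_\eps$ converges, in $L^\infty_{\rm loc}$ for $t>s$, to the solution of \eqref{parab} with $\rho(s)=\av{f_0}$.
\item If $f_\eps(s)=|B_\eps|^{-1}\one_{B(y,\eps)}$, then $f_\eps$ converges, in $L^\infty_{\rm loc}$ for $t>s$, to $\Gamma_A(\cdot,\cdot;s,y)$.
\item Let $D$ be a smooth bounded domain. If $f_\eps$ solves \eqref{eqeps} in $(s,\infty)\times D$ with zero incoming boundary data and $f_\eps(s)=f_0\in L^\infty(D\times V)$, then $f_\eps$ converges in $L^\infty_{\rm loc}$ to the solution of \eqref{parab} with $\rho=0$ on $\partial D$ and $\rho(s)=\av{f_0}$.
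\end{enumerate}
If the kernels $k_\eps$ do not depend on time, neither does $A$.
\end{theorem}

\begin{proof}
{\em Step 1}. Let $f_\eps$ be as in (ii). Then $|f_\eps|\le\|f_0\|_\infty$, so a subsequence converges in $L^\infty_{\rm loc}$ to some $\rho$. By \eqref{laws} and \eqref{de}, $\int_s^\infty\!\int d_\eps\le C\|f_0\|_2^2$. Hence, along a further subsequence, $j_\eps\rightharpoonup j$, with $\nabla\rho,j\in L^2((s,\infty)\times\R^d)$. By \eqref{laws}, $\rho\in C([s,\infty);L^2(\R^d))$ and $\rho(s)=\av{f_0}$.

Fix a countable family of functions $\varphi\in C_c^\infty(\R^d)$ whose gradients span $\R^d$ at each point. By a diagonal argument we choose a subsequence along which the above limits $(\rho^{s,\varphi},j^{s,\varphi})$ exist for all these data $f_0=\varphi$ and all rational $s$. Let $\mathcal G(t,x)\subset\R^d\times\R^d$ be the span of the vectors $(\nabla\rho^{s,\varphi},j^{s,\varphi})(t,x)$ with $s<t$. We apply Lemma \ref{lem:monotone} to the countably many rational combinations of these solutions. It follows that, for a.e. $(t,x)$,
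\begin{equation}\label{graph}
-J\cdot\xi\ge c(|\xi|^2+|J|^2)\qquad\text{for all }(\xi,J)\in\mathcal G(t,x).
\end{equation}
Thus $\mathcal G(t,x)$ is the graph of a linear map $-A(t,x)$, defined on a subspace $Y(t,x)$ of $\R^d$.

{\em Step 2}. We show that $Y=\R^d$ a.e. By \eqref{mono}, $\rho=\rho^{s,\varphi}$ satisfies
\[
\tfrac12\|\rho(t)-\varphi\|_2^2=\int_s^t\!\!\int j\cdot\nabla(\rho-\varphi)\le-c\int_s^t\|\nabla\rho\|_2^2+C(t-s)\|\nabla\varphi\|_2^2.
\]
Let $\rho_n=\rho^{i/n,\varphi}$ for $i/n<t<(i+1)/n$, $i\in\mathbb Z$. On bounded time intervals, $\rho_n\to\varphi$ in $L^2$ and $\nabla\rho_n$ is bounded in $L^2$, so $\nabla\rho_n\rightharpoonup\nabla\varphi$. The $L^2$ fields with values in $Y(t,x)$ a.e. form a closed linear subspace. Therefore $\nabla\varphi(x)\in Y(t,x)$ a.e., and the claim follows. The matrix $A$ is measurable, since at a.e. point it is determined by the first $d$-tuple of our countable family whose gradients are independent. It is elliptic by \eqref{graph}.

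{\em Step 3}. Let $\rho$ be as in (i) and let $j$ be a weak limit point of $j_\eps$. Arguing as in Step 1, the inequality in \eqref{graph} holds a.e. on the span of $\mathcal G(t,x)$ and $(\nabla\rho,j)(t,x)$. This span has therefore dimension at most $d$, so it equals $\mathcal G(t,x)$, and $j=-A\nabla\rho$. Step 2 shows that only one matrix has this property. If the kernels do not depend on time, all time translates of $A$ have it, so $A$ does not depend on time.

Property (ii) follows from (i), Step 1 and uniqueness for \eqref{parab}. In case (iii), \eqref{bump} gives
\[
f_\eps(t,x,v)\le C(\eps^2+t-s)^{-d/2}e^{-c|x-y|^2/(\eps^2+t-s)}.
\]
So every limit point $\rho$ solves \eqref{parab}, has mass $1$ and obeys the same bound with $\eps=0$. Letting $r\downarrow s$ in $\rho(t,x)=\int\Gamma_A(t,x;r,\xi)\rho(r,\xi)\,d\xi$, we obtain (iii).

{\em Step 4}. In case (iv), $|f_\eps|\le\|f_0\|_\infty$, and Green's formula gives
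\[
\int_s^\infty\!\!\int_De_\eps+\frac1\eps\int_s^\infty\!\!\int_{\partial D}\av{(v\cdot n)^+f_\eps^2}\le\|f_0\|_2^2,
\]
where $n$ is the outer normal. Every limit point $\rho$ solves \eqref{parab} in $(s,\infty)\times D$. It takes the initial value $\av{f_0}$ because, by \eqref{de}, $j_\eps$ is bounded in $L^2((s,\infty)\times D')$ for every $D'\Subset D$. Now extend $f_\eps$ and $\rho$ by zero outside $D$. Then, in $(s,\infty)\times\R^d$,
\[
\eps\partial_t\av{vf_\eps}+\dv\av{v\otimes vf_\eps}=\eps^{-1}\av{v\cL_\eps f_\eps}-\av{v(v\cdot n)^+f_\eps}\,\mathcal H^{d-1}|_{\partial D}.
\]
The first term on the right is bounded in $L^2$ by \eqref{qbounds}, and the second one tends to $0$ in the sense of distributions. As $\av{v\otimes v}$ is invertible, the extension of $\rho$ has its gradient in $L^2((s,\infty)\times\R^d)$. So $\rho(t)\in H_0^1(D)$ for a.e. $t$, and $\rho$ is the unique energy solution of the Dirichlet problem.
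\end{proof}

The next statement concerns the boundary value problem studied in \cite{BH}.

\begin{corollary}\label{cor:BH}
Let $\mu$ satisfy Hypothesis $\ref{hyp}${\rm(i)}, let $D\subset\R^d$ be a smooth bounded domain, and let $\sigma_\eps:D\to[\gamma,\Lambda]$ be arbitrary measurable functions. Every sequence $\eps\to0$ has a subsequence, with an associated bounded and uniformly elliptic matrix $A(x)$, along which the following holds. For each $g\in L^2(D)$, the solution of
\[
u_\eps+\eps^{-1}v\cdot\nabla_xu_\eps+\eps^{-2}\sigma_\eps(u_\eps-\av{u_\eps})=g\quad\text{in }D\times V,
\]
with zero incoming data, converges strongly in $L^2(D\times V)$ to the solution $u\in H_0^1(D)$ of $u-\dv(A\nabla u)=g$.
\end{corollary}

\begin{proof}
Extend $\sigma_\eps$ by $\gamma$ outside $D$ and take $k_\eps=\sigma_\eps(\eps x)$. Then $u_\eps=\int_0^\infty e^{-t}f_\eps(t)\,dt$, where $f_\eps$ is as in Theorem \ref{thm:limit}(iv) with $s=0$ and $f_0=g$. For bounded $g$ we conclude by dominated convergence. The general case follows because the maps $g\mapsto u_\eps$ and $g\mapsto u$ are contractions in $L^2$.
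\end{proof}

\subsection{Stationary ergodic media}
Let $(\mathsf T_\zeta)_{\zeta\in\R^{1+d}}$ be a measurable, measure preserving and ergodic action on a probability space $(\Omega,\mathbb P)$. It may be trivial in the time direction. A random field is \emph{stationary} if it has the form $\mathbf g(\mathsf T_{(t,x)}\omega)$, with $\mathbf g$ measurable and possibly dependent on the velocities. We use the multiparameter ergodic theorem \cite[Section 6.2]{Krengel} in the following form: if $\mathbf g\in L^1(\Omega)$, then almost surely the mean of $\mathbf g(\mathsf T_{(t/\eps^2,x/\eps)}\omega)$ over every box converges to $\EE\mathbf g$.

\begin{theorem}\label{thm:random}
Let $k$ be a stationary kernel which satisfies Hypotheses $\ref{hyp}$ almost surely, with deterministic constants, and let $k_\eps=k$. There is a constant deterministic matrix $\bar A$ such that, almost surely, the conclusions of Theorem $\ref{thm:limit}$ hold with $A=\bar A$ as $\eps\to0$, without passing to subsequences. In particular, Theorem $\ref{thm:limit}${\rm(iii)} is an almost sure Gaussian local limit theorem.
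\end{theorem}

\begin{proof}
We construct correctors by the resolvent method of \cite{PV}. Let $\xi$ be a vector of the canonical basis and $0<\lambda\le1$. The bounded stationary field $\psi_\lambda(t)=-\int_0^\infty e^{-\lambda r}U(t,t-r)(\xi\cdot v)\,dr$ is such that $u_\lambda=\xi\cdot x+\psi_\lambda$ solves
\begin{equation}\label{corr}
(\partial_t+v\cdot\nabla_x-\cL)u_\lambda=-\lambda\psi_\lambda.
\end{equation}
The fields $b_\lambda=u_\lambda-\bar u_\lambda$ and $\nabla\bar u_\lambda$ are stationary, and $\EE\nabla\bar u_\lambda=\xi$. Multiplying \eqref{corr} by $2\psi_\lambda$ and taking expectations, and then using Lemma \ref{lem:coerc}, we get
\[
\EE\av{2\lambda\psi_\lambda^2+q(u_\lambda)}=-2\EE\av{(\xi\cdot v)b_\lambda},\qquad\EE\big(\av{b_\lambda^2}+|\nabla\bar u_\lambda|^2\big)\le C\EE\av{q(u_\lambda)+\lambda^2\psi_\lambda^2}.
\]
Hence all these quantities are bounded, and $\lambda\psi_\lambda\to0$ in $L^2(\Omega\times V)$. Along a sequence $\lambda\to0$, $b_\lambda$ and $\nabla\bar u_\lambda$ converge weakly to square integrable stationary fields $b$ and $G$, with $\EE G=\xi$. Moreover, $\partial_t\bar u_\lambda=-\dv\vartheta*\av{vb_\lambda}-\lambda\bar\psi_\lambda$ converges weakly to $G_0=-\dv\vartheta*\av{vb}$.

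Equation \eqref{corr}, and the fact that $(\partial_t\bar u_\lambda,\nabla\bar u_\lambda)$ is curl free, are linear relations among these fields and pass to the weak limit. So, almost surely, $(G_0,G)$ is the space-time gradient of a function $w\in H^1_{\rm loc}(\R^{1+d})$, and $w+b$ solves \eqref{eq}.

Let $w_\eps=\eps w(t/\eps^2,x/\eps)-c_\eps$, where the constant $c_\eps$ makes the mean over $(0,1)\times B_1$ vanish. Then $f_\eps=w_\eps+\eps b(t/\eps^2,x/\eps,v)$ solves \eqref{eqeps}. By the ergodic theorem, almost surely and in $L^2_{\rm loc}$,
\[
f_\eps-w_\eps\to0,\qquad\nabla w_\eps\rightharpoonup\xi,\qquad j_\eps\rightharpoonup\EE\av{vb}=:-\bar A\xi.
\]
Further, $-\partial_tw_\eps$ is the divergence of the mollification of $j_\eps$ at scale $\eps$. By the Poincar\'e inequality and the Aubin--Lions lemma, $(w_\eps)$ is precompact in $L^2_{\rm loc}$. Its limit points have gradient $\xi$ and time derivative $0$, so $f_\eps\to\xi\cdot x$ in $L^2_{\rm loc}$. By Theorem \ref{thm:limit}(i), the matrix $A$ associated with any subsequence satisfies $A\xi=\bar A\xi$. Thus $A=\bar A$ for all subsequences, and the whole family converges.
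\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Radiative transfer in a medium with voids}
Let $d\ge2$, let $\mu$ be the uniform measure on the unit sphere, and let $k=\sigma(x)$ be the indicator function of the complement of a union of balls, of radius at most $1$ and at mutual distance at least $1$. A segment of length $3$ spends length at least $1$ outside the balls, so Hypotheses \ref{hyp} hold with $T=3$ and $\gamma=1/3$. All our estimates are uniform over the arrangements of the balls, and \eqref{GL} holds for $|x-y|\le(1-\delta)\tau$, for any $\delta>0$.

Since no regularity in $(t,x)$ is required, the estimates also apply to nonlinear grey models, in which $k=\sigma(\av f)$ lies between two positive constants. In particular, their solutions satisfy \eqref{holdereps} uniformly in the Rosseland scaling.

\subsection{The torus}
Let $k$ be $\mathbb Z^d$-periodic in $x$. Proposition \ref{prop:doeblin}, with $r_0=\sqrt d$, provides a time $T_*$ such that
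\[
U(s+T_*,s)f\ge c\int_{[0,1]^d\times V}f\,dm
\]
for all periodic $f\ge0$. This is the Doeblin bound sought in \cite{EM} for velocities on the sphere, here for measurable and time-dependent rates. It gives exponential relaxation in $L^1$ and in $L^\infty$, at a rate which depends only on $\mu,\Lambda,T,\gamma$.

\subsection{Discrete velocities}
The assumption on hyperplanes in Hypothesis \ref{hyp}(i) cannot be dropped. Let $d=2$, let $\mu$ be uniform on $\{\pm e_1,\pm e_2\}$, and let $k=\sigma(x)$ be equal to $1$ if $\lfloor x_1\rfloor+\lfloor x_2\rfloor$ is even and to $0$ otherwise. Then \eqref{gcc} holds with $T=2$ and $\gamma=1/2$. Define
\[
f(x,\pm e_1)=\one_{\{\lfloor x_2\rfloor\text{ even}\}},\qquad f(x,\pm e_2)=\one_{\{\lfloor x_1\rfloor\text{ even}\}}.
\]
This function is constant along characteristics, and it does not depend on $v$ where $\sigma\ne0$. It is therefore a bounded nonconstant stationary solution, and \eqref{GL}, \eqref{H1} and \eqref{holder} all fail.

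\end{document}
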